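\documentstyle[preprint,aps]{revtex}

\begin{document}
\draft
\title{From random criticality to arbitrary thermal singularities in layered
planar Ising models.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
Planar Ising ferromagnets with an arbitrary sequence of layers are treated
rigorously on the lattice. The thermal potential is shown to fix the kinks of
the energy profile, as conjectured by Mikheev, and to bound all temperature
derivatives of the free energy. It does not determine the singularity. For
random layerings with rapidly decaying correlations, the singular parts that
occur at $T_c$ are precisely all the infinitely differentiable functions. In
particular, such a ferromagnet can order at a temperature at which its free
energy is analytic.
\end{abstract}

\narrowtext

A critical point is normally recognized by a singularity of the free energy,
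whose form is expected to depend only on a few large-scale features of the
system. Quenched disorder complicates the picture, because rare regions that
are locally critical bring singularities of their own \cite{rare}. These are
usually regarded as a weak background, against which the singularity of the
critical fixed point remains visible. It is natural to ask whether the two
can interfere, even to the point of cancelling.

Here I answer this question for layered planar Ising models, whose bonds vary
only from row to row. For independent random rows McCoy and Wu \cite{MW}
predicted a free energy that is infinitely differentiable but not analytic at
$T_c$. The theory was developed further in \cite{SM,dsf}, and for aperiodic
sequences in \cite{Luck}. Mikheev \cite{M}, building on \cite{MF}, brought
surfaces, films, quasiperiodic and random multilayers into one
renormalization scheme, which classifies them by the growth of a {\em thermal
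potential} $g$. He conjectured that the energy profile of a generic layering
consists, at small wave numbers, of kinks at the large extrema of $g$. He also
argued that the singularity of a random multilayer at $T_c$ depends only on
the random-walk growth of $g$. The closest rigorous results concern
independent disorder. Comets, Giacomin and Greenblatt \cite{CGG} established
the McCoy-Wu singularity within a continuum approximation. Collin, Giacomin
and Hu \cite{CGH} proved the kink picture, predicted also in \cite{FLM}, for
an Ising chain in independent centered fields.

This work shows that $g$ locates the kinks and bounds the singularity for
{\em every} layering, and then finds all the singularities of the random
class. Let $K_z$ be the reduced coupling within row $z$, and $K'_z$ that
between rows $z$ and $z+1$. Both are proportional to $1/T$, and the bond
energies lie between two positive constants. Put
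\begin{equation}
t_z=\ln\coth K'_z-2K_z,\qquad g(z)-g(z-1)=2t_z .
\end{equation}
For a stationary ergodic layering the disorder average $\bar t$ increases
strictly with $T$. Its zero $T_c$ is, as will be verified, the temperature at
which spontaneous magnetization appears. I write $b=\ln(T_c/T)$ and
$\phi=-f/k_BT$, where $f$ is the free energy per site.

The {\em random class} ${\cal R}$ consists of the stationary layerings made of
independent, identically distributed blocks of rows, subject to two
conditions. The block thickness $N$ has finite moments of all orders, and the
increment of $g$ across a block at $T_c$ is not almost surely zero. Thus $g$
is a random walk on large scales. The McCoy-Wu model has $N=1$. If single rows
occur among the blocks, as they do in the models constructed below,
correlations between distant rows decay faster than any power
\cite{Lindvall}. The main result has two parts.

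(A) {\em For every model in ${\cal R}$, $\phi$ is infinitely differentiable
near $T_c$.}

(B) {\em Take any model in ${\cal R}$, any $0<\eta<1$ and $b_0>0$, and any
infinitely differentiable real function $\psi(b)$. By admitting additional
blocks, which occupy the fraction $\eta$ of the rows, one can obtain a model
in ${\cal R}$ with the same $T_c$ for which $\phi-\psi$ is a trigonometric
polynomial in $b$ on $|b|\le b_0$.}

So, up to analytic terms, the free energies of ${\cal R}$ near $T_c$ are
exactly the smooth functions. Part (A) is the direction expected since
\cite{MW}, while (B) shows that nothing more is true. The choice $\psi=0$
gives a ferromagnet that orders at $T_c$ with an analytic free energy. Related
phenomena are known on the Cayley tree \cite{tree} and for specially built
continuous potentials on shift spaces, where the pressure can be prescribed at
will \cite{KQ}. I know of no earlier example among nearest-neighbor
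ferromagnets on a Euclidean lattice.

The starting point is the free-fermion solution \cite{MW,SM,SML}. For a strip
of rows $1,\dots,N$ with free edges, the logarithm of the partition function
per column is $F-\ln\cosh K'_N$, where
\begin{equation}
F=\frac12\sum_{z=1}^N\ln(2\sinh 2K'_z)+\frac1{2\pi}\int_0^\pi\ln P_{++}\,dq,
\qquad P=A_1\cdots A_N,
\label{F}
\end{equation}
and, with the row label omitted,
\begin{equation}
A=\left(\begin{array}{cc}
\cosh 2K-\sinh 2K\cos q&\sinh 2K\sin q\\
\sinh 2K\sin q&\cosh 2K+\sinh 2K\cos q\end{array}\right)
\left(\begin{array}{cc}\coth K'&0\\0&\tanh K'\end{array}\right).
\end{equation}
The matrix indices are $+,-$, in this order. Below, $b$ stays in a bounded
interval, and $C,c,C_k,c_k$ denote positive constants that do not depend on
$q$ or on the number of rows. Changing one bond changes the logarithm of the
partition function by a bounded amount. Hence altering a row changes $F$ by at
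most $C$, and for two stacks of rows $S,S'$
\begin{equation}
|F(SS')-F(S)-F(S')|\le C .
\label{add}
\end{equation}
The limit of $F/N$ is $\phi$.

The matrices $A_z$ have positive entries and unit determinant. They define an
Ising chain with weight $\prod_zA_z(s_{z-1},s_z)$, whose magnetization
$\langle s_z\rangle$ is the lattice counterpart of the energy profile
$\varepsilon_q(z)$ of \cite{M}. The diagonal entries are
$\lambda_ze^{\pm t_z(q)}$, with $\lambda_z\ge1$ and
\begin{equation}
0\le t_z(q)-t_z\le Cq^2,\qquad t_z(q)\ge c\quad\mbox{for }q\ge\pi/2 .
\label{tq}
\end{equation}
Let $g_q$ be the potential built from $t_z(q)$, and put $\Gamma=1-2\ln\sin q$.
Up to a constant, the weight of the chain is $\exp\sum_zt_z(q)s_z$ times a
factor between $ce^{-\Gamma/2}$ and $Ce^{-\Gamma/2}$ for each {\em kink}
$s_{z-1}\ne s_z$. Every $b$-derivative of $\ln A_z(s,s')$ is bounded uniformly
in $q$, since the factor $\sin q$ drops out.

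The position of the kinks follows from a Peierls argument. Take $x<z\le y$.
Let $g_+$ be the maximum of $g_q$ on $[x,z)$ and $g_-$ its minimum on $[z,y]$.
Then, whatever the rest of the chain,
\begin{eqnarray}
&&1-\langle s_z\rangle\le C(y-x)^2e^{-\Delta},\label{kink}\\
&&\Delta=\min\{\Gamma-g_++g_-,\ g_--g_q(x),\ g_q(y)-g_+,\
g_q(y)-g_q(x)-\Gamma\}.\nonumber
\end{eqnarray}
Indeed, if $s_z=-1$, let $(i,j]$ be the maximal run of minus spins within
$(x,y]$ that contains $z$. Reversing this run multiplies the field factor by
$e^{g_q(j)-g_q(i)}$. It removes a kink at the left end if $i>x$, and at worst
creates one if $i=x$; the right end is similar. The four cases give the four
entries of $\Delta$, so the weight is multiplied by at least $ce^\Delta$.
Summing over $i,j$ proves (\ref{kink}). The same bound holds with $s$ and
$g_q$ both reversed in sign.

Following \cite{NP}, call a point a $\Gamma$-minimum if $g_q$ rises by
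$\Gamma$ on both sides of it before returning below it, and define
$\Gamma$-maxima likewise. Between a $\Gamma$-minimum $x$ and the next
$\Gamma$-maximum $y$, all four entries of $\Delta$ are nonnegative. Suppose
that $\Gamma^{-1}g_q(\Gamma^{1/x_g}u)$ converges in law as $q\to0$, locally
uniformly in $u$, to a continuous process. Suppose also that, almost surely,
the origin lies between consecutive $1$-extrema of this process with all four
entries strictly positive. Then $\Delta$ is of order $\Gamma$, while $y-x$
grows only as a power of $\Gamma$. Therefore $|\langle s_0\rangle|\to1$ in
probability, and the sign is that of the slope between the two extrema. This
is the kink picture of \cite{M}, with no assumption of independence.

For ${\cal R}$ the hypothesis holds with $x_g=\frac12$, by the invariance
principle for sums over blocks. The limit is a Brownian motion, with a drift
if $\bar t\,\Gamma$ is held at a nonzero value. All members of ${\cal R}$ thus
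share the same scaling limit of the profile, with the lengths
$\xi_\perp\propto\bar t^{\,-2}$ and $\ln\xi_\parallel\propto|\bar t|^{-1}$
found in \cite{dsf,M}.

The potential also controls correlations. For a stretch of rows $(x,y]$ with
matrix product $P$, put $\kappa=1/(P_{++}P_{--})$. Configurations with a
single kink give $P_{+-}P_{-+}\ge c\,\xi_q^2\sin^2q$, where $\xi_q$ is defined
below. Since $\det P=1$,
\begin{equation}
\kappa\le\frac1{1+c\,\xi_q^2\sin^2q},\qquad
\xi_q(x,y)^2=\sum_{x\le i<y}e^{g_q(i)}\sum_{x\le j<y}e^{-g_q(j)} .
\label{kappa}
\end{equation}
Note that $\xi_q\ge y-x$, and that $\xi_q^2\ge ce^V$ if $g_q$ varies by $V$ on
$[x,y]$. By positivity of the entries, $\kappa$ is submultiplicative under
concatenation of stretches.

If $v$ is the vector of weights supplied by the chain beyond $y$, the
probabilities of $s_y=+1$ given $s_x=\pm1$ differ by
$v_+v_-/[(Pv)_+(Pv)_-]\le\kappa$. By the Markov property, observables on
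opposite sides of the stretch therefore have a covariance of at most $\kappa$
times the product of their supremum norms. A joint cumulant vanishes when its
arguments split into two independent groups. Comparing moments with that case
gives
\begin{equation}
|\langle O_1;\dots;O_m\rangle|\le C_m\,\kappa\prod_i\|O_i\|
\label{cum}
\end{equation}
whenever the stretch separates the $O_i$ into two nonempty groups. The
constant does not depend on the boundary weights of the chain.

Now $\partial_b^k\ln P_{++}$ is a sum of joint cumulants of at most $k$
observables $\partial_b^j\ln A_z(s_{z-1},s_z)$, whose orders $j$ add up to
$k$. As in other proofs of smoothness from decay of correlations \cite{DKP},
I apply (\ref{cum}) to the longest gap between these observables. A stretch of
$u$ rows is the longest gap in at most $C_ku^{k-2}$ terms, and at most $C_kN$
terms have no gap.

The integral of $\kappa$ over $q$ splits into three parts. For $q\le u^{-1/2}$
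one has $\xi_q\ge c\xi_0$ by (\ref{tq}), which contributes at most $C/\xi_0$.
For $u^{-1/2}\le q\le\pi/2$, each piece of $\lceil1/q\rceil$ rows has
$\kappa\le1-c$, so that $\kappa\le Ce^{-cqu}$. For $q\ge\pi/2$ one has
$\xi_q\ge ce^{cu}$. The last two parts contribute at most $Ce^{-c\sqrt u}$.
Hence, for every layering and every $k\ge2$,
\begin{equation}
|\partial_b^kF|\le C_k\Big[N+\sum_{0\le x<y\le N}
\frac{(y-x)^{k-2}}{\xi_0(x,y)}\Big].
\label{upper}
\end{equation}
For a uniform off-critical film of $L$ rows, $\xi_0\propto e^{|t|L}$ is the
crossover length $\xi_\parallel$ of \cite{M}. If the disorder average of
$1/\xi_0(0,u)$ is $O(u^{-\zeta})$, the derivatives of order $k<1+\zeta$ stay
bounded per row, as scaling with a dynamic exponent $\zeta$ would predict.

The free energy is not going to reveal the transition, so I include a direct
proof of the familiar criterion \cite{MW,SM} for its location. Two spins a
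distance $x$ apart in the first row of a free strip have the correlation
\cite{MW}
\begin{equation}
G(x)=\frac1\pi\int_0^\pi\frac{\sin qx}{\rho_1(q)}\,dq,\qquad
\rho_z=\frac{(A_z\cdots A_N)_{++}}{(A_z\cdots A_N)_{-+}} .
\end{equation}
The ratios obey $\rho_z\le e^{2t_z(q)}\rho_{z+1}+Cq$. If $\bar t<0$, iteration
together with (\ref{tq}) and the ergodic theorem gives
$\limsup_N\rho_1\le C'q$ for all $q$ below some $q_1$, with $C'$ almost surely
finite. By Griffiths' inequality $G$ increases with $N$. The sum
$\sum_{x\ge1}e^{-\epsilon x}\sin qx$ is positive, and is at least
$cq/(\epsilon^2+q^2)$ for small $q$ and $\epsilon$. Fatou's lemma then gives,
in the half-plane,
\[
\sum_{x\ge1}e^{-\epsilon x}G(x)\ge\frac c{C'}\int_0^{q_1}
\frac{dq}{\epsilon^2+q^2},
\]
which is of order $1/\epsilon$. Since $G$ is nonincreasing in $x$ \cite{MMS},
it stays bounded away from zero. The full plane is then magnetized, again by
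Griffiths' inequality.

If $\bar t>0$, the dual model has $\bar t<0$, so the edges of its upper and
lower free half-planes are ordered. In the random-cluster representation
\cite{Grimmett}, a dual path in each half-plane and two dual bonds joining
them form a circuit around a segment of a given row. The probability of this
event is bounded below uniformly in the length of the segment. Ergodicity
along the row then excludes an infinite cluster in the wired state, and the
magnetization vanishes.

Consider now independent blocks with $\overline N<\infty$. For a block with
matrix product $P$, put $B=P/P_{++}$. By (\ref{F}), the value of $F$ for $\nu$
consecutive blocks exceeds the sum of their separate values by
$(2\pi)^{-1}\int_0^\pi\ln(B_1\cdots B_\nu)_{++}\,dq$. Let $J_\nu(b)$ be the
disorder average of this excess divided by $\nu$. By (\ref{add}), $J_\nu$ is
bounded and lies within $C/\nu$ of a limit $J$. The law of large numbers gives
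\begin{equation}
\overline N\,\phi=\overline F+J ,
\label{split}
\end{equation}
where the averages refer to one block. Each $J_\nu$ is continuous under
changes of the block law in total variation, uniformly in $b$, and hence so is
$J$.

I claim that {\em all derivatives of $J$ are bounded on an interval of $b$ if
the following two conditions hold there, and that the bounds depend only on
the constants in these conditions and on the range of the couplings.}

(i) There are $q_0,\delta>0$ such that, for $q\le q_0$, the increment of $g_q$
across a block falls in any interval of length $\delta$ with probability at
most $1-\delta$.

(ii) For each $k\ge1$, every moment of
$Y_k=\max_{s,s'}|\partial_b^k\ln B(s,s')|$ is bounded by a constant times a
power of $\Gamma$.

By (i) and the Kolmogorov-Rogozin inequality \cite{Petrov}, a sum of $\nu$
increments lies in $[-\Gamma,\Gamma]$ with probability at most
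$C\Gamma/\sqrt\nu$. So $g_q$ varies by $\Gamma$ across
$\lceil C\Gamma^2\rceil$ blocks with probability at least $\frac12$, and
(\ref{kappa}) gives $\bar\kappa\le1-c$ for such a stretch. For $q\ge q_0$ the
same bound follows from (\ref{tq}) and (\ref{kappa}) without averaging.
Independence and submultiplicativity now give
$\bar\kappa\le Ce^{-cu/\Gamma^2}$ for $u$ blocks.

Repeat the cumulant expansion with one step per block and with the observables
$\partial_b^j\ln B$. The $\kappa$ of the longest gap is independent of the
blocks that carry the observables. By (ii) and H\"older's inequality,
\[
\nu^{-1}\,\overline{|\partial_b^k\ln(B_1\cdots B_\nu)_{++}|}\le
C_k\Gamma^{p_k}\sum_{u\ge0}(u+2)^ke^{-cu/\Gamma^2}
\]
for some $p_k$. The right side is bounded by a power of $\Gamma$, and is
therefore integrable over $q$. The derivatives of $J_\nu$ are thus bounded
uniformly in $\nu$, which proves the claim.

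Statement (A) follows at once. At $q=b=0$ the increment has mean zero and is
not almost surely zero, so it is not constant. By continuity, (i) holds for
small $q$ and $b$. Both $Y_k$ and $|\partial_b^kF|$ are at most $C_kN^k$. This
gives (ii) and the smoothness of $\overline F$, and (\ref{split}) completes
the proof.

For (B), I insert thick slabs that are critical at various temperatures, and
screen them from their surroundings. From now on $|b|\le b_0+1$, and the
constants may depend on $b_0$, $\eta$ and the original model. Let $K_c$ be the
critical coupling of the isotropic lattice. For an integer $n\ge1$ and
$|\tau|\le b_0+3$, put $\sigma=b+\tau$. The slab $(n,\tau)$ has a core of
$n^5$ rows with $K=K'=K_ce^\sigma$. On each side of the core lies a buffer of
$n$ rows with $K=K'=K_ce^{\sigma-2b_0-5}$, so the buffers always have
$t\ge c$. The value of $F$ per row of the slab is a function $\phi_n(\sigma)$
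of $b+\tau$ alone.

Three properties of the slabs are needed, all uniform in $n$ and $\tau$.
First, replacing the $2n$ buffer rows by core rows and using (\ref{add}) gives
\begin{equation}
|\phi_n(\sigma)-\phi_\infty(\sigma)|\le Cn^{-4},
\label{ons}
\end{equation}
where $\phi_\infty$ is Onsager's function. Second, all derivatives of $\phi_n$
are bounded on $|\sigma|\ge\frac12$. In that range every stretch of $u$ rows
contains a uniform off-critical piece of at least $u/3$ rows, so
$\xi_0\ge ce^{cu}$ and (\ref{upper}) applies. The third property expresses the
screening, and holds for all $\sigma$:
\begin{equation}
Y_k\le C_k\Gamma^{5k}.
\label{screen}
\end{equation}

To prove it, write $\ln B(s,s')=\ln(P_{ss'}/P_{+s'})+\ln(P_{+s'}/P_{++})$. The
two terms are treated alike, from the two ends of the slab, so consider the
first with $s=-$. Fix the last spin of the chain at $s'$. Give $s_0$ weights,
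independent of $b$, such that the probability $p(b)$ of $s_0=+1$ equals
$\frac12$ at the temperature under consideration. The term is then
$\ln[(1-p)/p]$ plus a constant. By the chain rule it suffices to show that
$|\partial_b^kp|\le C_k\Gamma^{5k}$ for every $k$.

This derivative is a sum of cumulants of the indicator of $s_0=+1$ with at
most $k$ row observables. There are at most $C_ku^{k-1}$ terms whose farthest
observable is in row $u$. Each has a gap of at least $\min(u,n)/k-1$
consecutive buffer rows. Since $u\le3n^5$, one has
$\min(u,n)\ge(u/3)^{1/5}$. By (\ref{tq}) and (\ref{kappa}), a gap of $\ell$
buffer rows has $\kappa\le\min(1,Ce^{\Gamma-c\ell})$. So (\ref{cum}) gives
\[
|\partial_b^kp|\le C_k\sum_{u\ge1}u^{k-1}
\min\big(1,Ce^{\Gamma-c_ku^{1/5}}\big)\le C_k\Gamma^{5k},
\]
which proves (\ref{screen}).

The slab $n$ will supply one Fourier mode of the free energy, of frequency
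$\omega_n=\pi n/(b_0+1)$. Fix three smooth cutoff functions with values in
$[0,1]$. The function $\chi_0$ equals one on $[-\frac12,\frac12]$ and vanishes
outside $[-1,1]$. The function $\chi_1$ equals one on $[-b_0,b_0]$ and has
support inside $(-b_0-1,b_0+1)$. The function $\chi$ equals one on
$[-b_0-2,b_0+2]$ and vanishes outside $[-b_0-3,b_0+3]$.

Onsager's $\phi_\infty$ is analytic for $\sigma\ne0$. Near zero it equals
$E(\sigma)\sigma^2\ln|\sigma|$ plus an analytic function, with $E$ analytic
and $E(0)\ne0$ \cite{Onsager}. The Fourier transform of $\sigma^2\ln|\sigma|$
is $2\pi/|\omega|^3$, so (\ref{ons}) yields
\begin{equation}
\mu_n\equiv\int\chi_0(\sigma)e^{i\omega_n\sigma}\phi_n(\sigma)\,d\sigma
=2\pi E(0)\,\omega_n^{-3}+O(n^{-4}).
\label{mu}
\end{equation}
In particular $|\mu_n|\ge cn^{-3}$ for large $n$.

I specify the new model by the fraction of rows that each kind of block
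occupies. The probability of a block is then proportional to this fraction
divided by its thickness. The original blocks keep their relative
probabilities and occupy the fraction $1-\eta$. For $n\ge n_0$, the slabs
$(n,\tau)$ occupy the fraction
\begin{equation}
\chi(\tau)\,[\,w_n+{\rm Re}(a_ne^{i\omega_n\tau})\,]\,d\tau,
\qquad|a_n|\le w_n,
\label{law}
\end{equation}
with weights $w_n$ and complex amplitudes $a_n$ still to be chosen. Finally,
single rows with $K=K'=K_ce^{b\mp1}$ occupy fractions $p_\pm$. These two
numbers are fixed by two linear conditions: the fractions add up to one, and
$\bar t=0$ at $b=0$.

The two single rows have opposite signs of $t$ at $b=0$. Hence there is
$\eta_0>0$ such that $p_\pm\ge c$ whenever
\begin{equation}
\sum_{n\ge n_0}w_n\le\eta_0 .
\label{small}
\end{equation}
In that case $1\le\overline N\le C$, and each of the two rows has probability
at least $c$. Their increments of $g_q$ differ by at least $c$ for
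$q\le\pi/2$, so (i) holds on the whole interval $|b|\le b_0+1$. Condition (ii)
holds by (\ref{screen}) for the slabs, and by $Y_k\le C_kN^k$ for the other
blocks. The derivatives of $J$ are therefore bounded by constants that {\em do
not depend on $n_0$, the $w_n$ or the $a_n$}, as long as (\ref{small}) holds.

The slabs of a given $n$ contribute to $\overline F/\overline N$ the integral
of $\phi_n(b+\tau)$ against (\ref{law}). This equals
\[
{\rm Re}\,[\,a_ne^{-i\omega_nb}(\mu_n+r_n(b))\,]
+w_n\int\chi(\sigma-b)\phi_n(\sigma)\,d\sigma,
\]
where
\[
r_n(b)=\int[\chi(\sigma-b)-\chi_0(\sigma)]\,e^{i\omega_n\sigma}
\phi_n(\sigma)\,d\sigma .
\]
In the term with $w_n$, derivatives in $b$ fall on $\chi$ and are at most
$C_kw_n$. The bracket in $r_n$ vanishes for $|\sigma|\le\frac12$, and
elsewhere all derivatives of $\phi_n$ are bounded. Integration by parts shows
that $r_n$ and its derivatives decay faster than any power of $n$. Hence
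$e^{-i\omega_nb}r_n(b)$ has derivatives bounded uniformly in $n$. The original
blocks and the single rows also contribute terms with bounded derivatives.
Altogether, (\ref{split}) becomes
\begin{equation}
\phi(b)={\rm Re}\sum_{n\ge n_0}a_n\mu_ne^{-i\omega_nb}+R(b;a),
\qquad|\partial_b^kR|\le C_k\quad(k\ge0),
\label{main}
\end{equation}
again with $C_k$ independent of $n_0$, $w$ and $a$ under (\ref{small}). The
remainder $R$ contains the random criticality of the whole system. It is not
known explicitly, but only these uniform bounds will be used.

Expand, on $|b|\le b_0+1$,
\[
\chi_1(b)\,[\psi(b)-R(b;a)]={\rm Re}\sum_{n\ge0}\gamma_n(a)e^{-i\omega_nb},
\]
and let $\psi_n$ be the corresponding coefficients of $\chi_1\psi$. By
(\ref{main}), $|\gamma_n(a)|\le|\psi_n|+C'_kn^{-k}$ for all $n\ge1$ and all
$k$, with constants $C'_k$ that are fixed before the weights are chosen. For
large $n$ define
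\begin{equation}
w_n=\big(|\psi_n|+\inf_kC'_kn^{-k}\big)\big/|\mu_n| .
\label{w}
\end{equation}
By (\ref{mu}) these weights decay faster than any power of $n$. So
(\ref{small}) holds once $n_0$ is large enough.

The sequences with $|a_n|\le w_n$ form a compact convex subset of $\ell^1$,
which the map $a_n\mapsto\gamma_n(a)/\mu_n$ sends into itself. The block law
depends continuously on $a$ in total variation. Hence $J$, $R$ and each
$\gamma_n$ are continuous in $a$, and the map is continuous by dominated
convergence. Schauder's theorem provides a fixed point. There
$a_n\mu_n=\gamma_n$ for all $n\ge n_0$, and on $|b|\le b_0$, where $\chi_1=1$,
Eq.~(\ref{main}) reads
\begin{equation}
\phi(b)=\psi(b)-{\rm Re}\sum_{n<n_0}\gamma_ne^{-i\omega_nb}.
\end{equation}
All moments of $N$ are finite, because $\sum_nw_nn^{5m}<\infty$ for every $m$.
The single rows make the increment of $g$ nonconstant, and $T_c$ is unchanged
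by construction. The model thus belongs to ${\cal R}$, and (B) is proved.

If only a finite mean thickness is required, the construction also gives
singularities of finite order. The existence of the fixed point used nothing
about $\psi$ except $\sum_nn^3|\psi_n|<\infty$. This allows $\psi$ to be
$|b|^{2-\alpha}$ times arbitrary amplitudes on the two sides of $T_c$, for
every specific heat exponent $\alpha<-1$. For $\alpha<-6$ the thickness still
has a finite variance, so that $g$ remains a random walk.

To reach $-1\le\alpha<0$, take a density $h(\tau)\ge0$ of small total mass,
supported in $[-1,1]$ and smooth except at zero. Write it as a sum of smooth
nonnegative functions $h_j$, and let additional slabs $(n_j,\tau)$ occupy the
fractions $h_j(\tau)d\tau$. The bounds on $J$ are unaffected. By (\ref{ons}),
if $n_j$ grows fast enough these slabs contribute
$\int h(\tau)\phi_\infty(b+\tau)d\tau$ plus a fixed function with five
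continuous derivatives. That function is cancelled by choosing $\psi$ to be
its negative. Multiplying Fourier transforms shows that
$h\propto|\tau|^{-1-\alpha}$ near zero gives the exponent $\alpha$ for
$-1<\alpha<0$, and that $h\propto\ln(1/|\tau|)$ gives $\alpha=-1$. Every
negative $\alpha$ therefore occurs in an ergodic layered model.

In conclusion, the thermal potential of an arbitrary layered planar Ising
ferromagnet locates the kinks of the energy profile by (\ref{kink}), and
limits the strength of the thermal singularity by (\ref{upper}). It does not
force any singularity to be present. Within the random class, where the
profile always has the same scaling limit, the free energy at $T_c$ is smooth
and otherwise arbitrary. An arbitrarily small admixture of extra layers can
make the free energy of a random multilayer analytic on any prescribed
temperature interval, removing the critical and Griffiths singularities there
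while keeping the transition. The cancellation requires tuned slabs of
unbounded thickness, with couplings that depend on the interval. The argument
does not decide whether it can occur for independent rows or for exponentially
decaying correlations.

\end{document}
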